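\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dlog}{dlog}

\keywords{Binary forms, discriminants, monogenicity, hyperelliptic curves, Vojta's conjecture}
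\subjclass[2010]{Primary: 11E76, 11R04. Secondary: 11J97, 11G30}

\begin{document}
\title[Binary forms of bounded discriminant]{Binary forms and rationally monogenic fields of bounded discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 4$ and $\kappa=(n+1)/(2n-2)$. Assuming Vojta's conjecture, we prove that the number of classes of irreducible integral binary forms of degree $n$ with $r$ real roots and absolute discriminant at most $N$ is $cN^{\kappa}+O(N^{\kappa-1/(2n^3)})$, where $c$ is the volume of a fundamental domain. The reducible classes satisfy the same formula with the constant $rc/(n-2)$. This extends Davenport's theorem on cubic forms to every degree. We deduce asymptotic formulas for the number of rationally monogenic fields of degree $n$ ordered by discriminant, and for the number of hyperelliptic curves of any given genus ordered by minimal discriminant. In this ordering a positive proportion of the curves have a rational Weierstrass point. The lower bounds in all these formulas are unconditional.
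\end{abstract}

\maketitle

\section{Introduction}
When the ring of integers $\cO_K$ of a number field $K$ has the form $\Z[\theta]$, one says that $K$ is monogenic. The search for $\theta$ leads to the discriminant form equations treated in \cite{EG17,Gaa19}. Aygin and Nguyen \cite{AN} proved that for a fixed square-free $k\geq 2$, the monogenic fields have density zero in the family $\Q(\sqrt[3]{k^2m})$. Their starting point is that these rings are governed by the binary forms $kX^3-mY^3$. Binary forms describe many more rings than monic polynomials do. Our purpose is to count these forms, and the fields that they describe, by discriminant in every degree.

Let $F=a_0X^n+a_1X^{n-1}Y+\cdots+a_nY^n$ be an integral form with discriminant $D(F)$. If $F$ is irreducible over $\Q$ and $F(\alpha,1)=0$, then $1$ and the numbers
\begin{equation}\label{eq:zeta}
\zeta_j=a_0\alpha^j+a_1\alpha^{j-1}+\cdots+a_{j-1}\alpha\qquad(1\leq j\leq n-1)
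\end{equation}
form a basis of an order $R_F$ of discriminant $D(F)$, which depends only on the $\GL_2(\Z)$-orbit of $\pm F$ \cite{BM72,Nak89}. Following Evertse \cite{Eve23}, we call $K$ \emph{rationally monogenic} if $\cO_K\cong R_F$ for some $F$. Every monogenic field and every cubic field has this property. By a \emph{class} we mean an $\SL_2(\Z)$-orbit of integral forms. The basic result about classes is the following \cite{BM72}:

\begin{theorem}[Birch--Merriman]\label{thm:BM}
There are only finitely many classes of given degree and given non-zero discriminant.
\end{theorem}

Evertse and Gy\H{o}ry \cite{EG91} made this effective. The obvious next question is how many classes there are on average. For $n=3$ it was answered by Davenport \cite{Dav51b}, whose formula underlies the Davenport--Heilbronn theorem on cubic fields \cite{DH71}. For $n\geq 4$ the known formulas use other orderings. Bhargava and Shankar \cite{BS15} count quartic forms by the size of their two invariants, and Bhargava and Yang \cite{BY22} count forms of any degree by the Julia invariant. The discriminant is harder because a form with clustered roots can have a small discriminant although every equivalent form has very large coefficients. Such forms lie in long thin regions where volume gives no control on the number of lattice points.

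Fix $n\geq 4$, and fix $r\equiv n$ mod $2$ with $0\leq r\leq n$. Put
$$\kappa=\frac{n+1}{2n-2}=\frac12+\frac1{n-1},\qquad
\iota=\begin{cases}1&\text{if $n$ is even,}\\ 2&\text{if $n$ is odd.}\end{cases}$$
Among the classes of degree $n$ with $0<\vert D\vert\leq N$ and exactly $r$ roots in $\bP^1(\R)$, let $\cS_r(N)$ be the set of irreducible ones and $\cT_r(N)$ the set of reducible ones. Let $c_{n,r}$ be the volume of a fundamental domain for $\SL_2(\Z)$ acting on the real forms with $r$ real roots and $0<\vert D\vert\leq 1$. We will see that it is finite.

Our main results assume Vojta's conjecture, stated below as Conjecture~\ref{conj:Vojta}. A proof of it was recently announced by OpenAI (see \cite[Theorem~2.2]{JOP}). That announcement is still being examined \cite[\S1.6]{Bar}, so we keep the conjecture as a hypothesis.

\begin{theorem}\label{thm:forms}
Assume Vojta's conjecture. As $N\to\infty$, we have
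\begin{align*}
\vert\cS_r(N)\vert&=c_{n,r}N^{\kappa}+O\big(N^{\kappa-1/(2n^3)}\big),\\
\vert\cT_r(N)\vert&=\frac{r}{n-2}\,c_{n,r}N^{\kappa}+O\big(N^{\kappa-1/(2n^3)}\big).
\end{align*}
\end{theorem}

Bhargava, Shankar, and Wang \cite{BSW2} used the orders $R_F$ to construct $\gg N^{\kappa}$ fields of degree $n$ and absolute discriminant at most $N$. The next result gives the exact number of fields that arise in this way:

\begin{theorem}\label{thm:fields}
Assume Vojta's conjecture. The number of isomorphism classes of rationally monogenic fields of degree $n$ with $r$ real embeddings and absolute discriminant at most $N$ is asymptotic to
$$\frac{\iota\,c_{n,r}}{4\zeta(2)\zeta(3)}\,N^{\frac12+\frac1{n-1}}.$$
\end{theorem}

Chan and Koymans \cite{CK} recently counted elliptic curves by minimal discriminant assuming ABC, and Jeong, Oh, and Park \cite{JOP} counted them by conductor assuming Vojta's conjecture. We obtain the discriminant count in higher genus. Here a hyperelliptic curve is a double cover of $\bP^1_{\Q}$.

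\begin{theorem}\label{thm:curves}
Assume Vojta's conjecture and let $g\geq 2$. There is $C_g>0$ such that the number of $\Q$-isomorphism classes of hyperelliptic curves of genus $g$ with minimal discriminant at most $N$ is asymptotic to $C_gN^{(2g+3)/(4g+2)}$. The proportion of these curves that have a rational Weierstrass point tends to a limit strictly between $0$ and $1$.
\end{theorem}

\begin{remark}
Vojta's conjecture enters only through the upper bound in Proposition~\ref{prop:tail}. The lower bounds contained in the above counting formulas are unconditional. We do not prove any of the upper bounds unconditionally.
\end{remark}

\begin{remark}
If $f$ is monic and irreducible of degree $n$, then $Y^{n+1}f(X/Y)$ has the same discriminant as $f$, and its class determines the field defined by $f$. Theorem~\ref{thm:forms} in degree $n+1$ therefore shows that only $O(N^{1/2+1/n})$ of the fields in Theorem~\ref{thm:fields} are monogenic, in agreement with the prediction in \cite{BSW1}.
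\end{remark}

We now outline the proofs. In Section~\ref{sec:boxes} we deduce from Vojta's conjecture that, up to a factor $H^{\epsilon}$, a box cut out by algebraic functions contains no more lattice points of size $H$ than its tangent boxes do. The idea that Vojta's conjecture forces points to repel each other is due to McKinnon \cite{McK11}, and it is applied to long tuples of points on $\bP^1$ in \cite{JOP}. In higher dimension the points may accumulate on subvarieties about which we know nothing, and the tangent boxes account for all such subvarieties at once. In Section~\ref{sec:large} we count the lattice points in the tangent boxes at a binary form by taking norms of certain determinants built from its roots. This controls the thin regions. Section~\ref{sec:small} obtains the main terms by geometry of numbers, and Section~\ref{sec:apps} applies the square-free sieves of \cite{BSW1,BSW2}.

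\section{Lattice points in curved boxes}\label{sec:boxes}
For an algebraic point $P$, let $d(P)$ be the logarithm of the root discriminant of $\Q(P)$. For a divisor $E$, let $N^{(1)}(E,P)$ be the sum of $(\log N\mathfrak p)/[\Q(P):\Q]$ over the primes $\mathfrak p$ of $\Q(P)$ at which $P$ meets $E$ in a fixed model. Our hypothesis is \cite[Conjecture~2.3]{Voj98}:

\begin{conjecture}[Vojta]\label{conj:Vojta}
Let $W$ be a smooth projective variety over $\Q$, let $E$ be a reduced normal crossings divisor and $A$ a big divisor on $W$, and let $\epsilon>0$ and $d_0\geq 1$. Then
$$h_{K_W+E}(P)\leq N^{(1)}(E,P)+d(P)+\epsilon h_A(P)+O(1)$$
for all points $P$ of degree at most $d_0$ outside a proper closed subset of $W$.
\end{conjecture}

We assume it throughout this section. For $P\in\Z^m$, write $\vert P\vert$ for the maximum of $1$ and the absolute values of the coordinates.

\begin{lemma}\label{lem:logform}
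Let $V\subseteq\bA^m$ be an irreducible closed subvariety over $\Q$ of dimension $d\geq1$. Let $u_1,\ldots,u_d$ be non-zero elements of a finite extension $K$ of $\Q(V)$, and put $\eta=\dlog u_1\wedge\cdots\wedge\dlog u_d$. There exist a smooth dense open set $U\subseteq V$ and a finite \'etale cover $U'\to U$ with function field $K$, on which the $u_i$ are units, with the following property. If $P\in U(\Q)\cap\Z^m$ and $\omega$ is the wedge product of a basis of $T_PV\cap\Z^m$, then $\vert\eta(\omega)\vert\ll\vert P\vert$ at every complex point of $U'$ above $P$.
\end{lemma}
\begin{proof}
Choose $U$ and $U'$ satisfying everything except the inequality. Write $U=W\setminus E$, where $W$ is smooth and projective, $E$ is a reduced normal crossings divisor, and $U\to\bA^m$ extends to a morphism $W\to\bP^m$. Give $K_W$ and $\cO(E)$ the $p$-adic metrics coming from a model and continuous metrics at infinity.

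Let $W'$ be the normalization of $W$ in $K$ and $E'$ the reduced preimage of $E$. In codimension one, $K_W+E$ pulls back to $K_{W'}+E'$, of which $\eta$ is a section. Hence the $j$-th elementary symmetric function of the branches of $\eta$ is a regular section of $j(K_W+E)$. Since $W(\C)$ is compact, all branches of $\eta$ have bounded norm in $K_W+E$.

Let $\omega^*$ be dual to $\omega$, so that $\eta=\eta(\omega)\omega^*$ at $P$. Let $\Vert\omega^*\Vert_\infty$ be its norm in $K_W+E$. It suffices to prove that $\Vert\omega^*\Vert_\infty\gg\vert P\vert^{-1}$. Since $\omega$ is primitive in $\bigwedge^d\Z^m$, the covector $\omega^*$ is an integral combination of the forms $dx_{i_1}\wedge\cdots\wedge dx_{i_d}$. These forms have poles only above the hyperplane at infinity, and $P$ is integral. So the $p$-adic norm of $\omega^*$ in $K_W$ is at most a constant $C_p$, with $C_p=1$ for almost all $p$. Computing the height with $\omega^*$ and the local Weil functions $\lambda_{E,p}$, we get
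\begin{align*}
h_{K_W+E}(P)&\geq-\log\Vert\omega^*\Vert_\infty+\sum_p\lambda_{E,p}(P)-O(1)\\
&\geq-\log\Vert\omega^*\Vert_\infty+N^{(1)}(E,P)-O(1).
\end{align*}
Now apply Conjecture~\ref{conj:Vojta} with $\epsilon=d_0=1$ and $A$ the pullback of a hyperplane, and remove the exceptional set from $U$.
\end{proof}

For the next statement, fix an open set $U\subseteq\bA^m$, a finite \'etale cover $\pi:\tilde U\to U$, and regular functions $\varphi_1,\ldots,\varphi_l$ on $\tilde U$, all over $\Q$. At each complex point of $\tilde U$ we regard $d\varphi_i$ as a linear form on $\C^m$.

\begin{proposition}\label{prop:boxes}
Let $H,M\geq1$ and $R_1,\ldots,R_l>0$. Let $S\subset\tilde U(\C)$ be a set that $\pi$ maps injectively into $\{x\in\Z^m:\vert x\vert\leq H\}$. Suppose that:
\begin{itemize}
\item[(a)] $\vert\varphi_i(P)-\varphi_i(P')\vert\leq R_i$ for all $i$ and all $P,P'\in S$;
\item[(b)] at each $P\in S$, at most $M$ vectors $v\in\Z^m$ satisfy $\vert d\varphi_i(v)\vert\leq R_i$ for all $i$.
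\end{itemize}
Then $\vert S\vert\ll MH^{\epsilon}$ for every $\epsilon>0$. The implied constant depends only on $\pi$, the $\varphi_i$, and $\epsilon$.
\end{proposition}
\begin{proof}
We begin with three reductions. First, replace $\tilde U$ by $\tilde U\times_U\tilde U$ and $P$ by $(P,\bar P)$, and use the $\varphi_i$ on both factors. Then at each point of $S$ the list of linear forms $d\varphi_i/R_i$ is stable under complex conjugation.

Second, choose a prime $q\in(2M,4M]$. A non-zero vector counted in (b) is not divisible by $q$, since otherwise (b) would count more than $q$ vectors. Averaging over linear forms $\ell$ with coefficients in $\{0,\ldots,q-1\}$, we find one such that, for at least half of the points of $S$, none of these vectors satisfies $q\mid\ell(v)$. We keep these points and split them according to the residue $a\in[0,q)$ of $\ell(\pi P)$ mod $q$. In each part we pass to $U\times\bA^1$ and append the integer coordinate $(\ell(\pi P)-a)/q=O(H)$. Each part now lies above the hyperplane $\ell(x)-qx_{m+1}=a$.

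Third, split each part into $O(H^{2l\epsilon})$ pieces on which (a) holds with $R_iH^{-\epsilon}$ in place of $R_i$, and rename these numbers $R_i$. In each piece $S$, at each of its points, we have
\begin{equation}\label{eq:long}
\max_i\vert d\varphi_i(v)\vert/R_i>H^{\epsilon}
\end{equation}
for every non-zero $v\in\Z^{m+1}$ parallel to the hyperplane. It remains to prove that the size of such a piece is bounded.

Suppose that there is a sequence of pieces with $\vert S\vert\to\infty$, and hence $H\to\infty$. Take its ultraproduct along a non-principal ultrafilter, keeping the same notation. Thus $S$ is an infinite subset of $\tilde U(\C^*)$, where the star denotes the ultrapower, and $H\in\R^*$ is infinite. Let $\tilde Z$ be an irreducible component of dimension $e\geq1$ of the Zariski closure of $S$ over $\C^*$, and put $Z=\pi(\tilde Z)$. Since $\pi(S\cap\tilde Z)$ is dense in $Z$, the equations of $Z$ of any given degree are determined by vanishing at finitely many of these points. So $Z$ is defined over a field $K_0=\Q(\mathbf{c})$, where $\mathbf c$ lists the coordinates of finitely many such points. Let $\pi P_0$ be one of them, with $P_0\in S$. Choose a transcendence basis $y_1,\ldots,y_b$ of $K_0$ among the entries of $\mathbf c$.

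Fix an integer $J>(b+1)/\epsilon$. By density and countable saturation, we can choose $P_1,\ldots,P_J\in S\cap\tilde Z$ whose images are independent generic points of $Z$ over $K_0$. The lattice $\Lambda_j=T_{\pi P_j}Z\cap(\Z^*)^{m+1}$ has rank $e$, and its non-zero vectors satisfy \eqref{eq:long}. By Minkowski's theorem, the Gram determinant of $\sum_i\vert d\varphi_i\vert^2/R_i^2$ on $\Lambda_j$ is $\gg H^{2\epsilon}$. Thanks to the first reduction, the Cauchy--Binet formula expresses this determinant as a sum of squared absolute values of $e\times e$ minors. So there is a set $I_j$ of $e$ indices such that
\begin{equation}\label{eq:minor}
\Big\vert\Big(\bigwedge_{i\in I_j}d\varphi_i\Big)(\omega_j)\Big\vert\gg H^{\epsilon}\prod_{i\in I_j}R_i,
\end{equation}
where $\omega_j$ is the wedge product of a basis of $\Lambda_j$. For $i\in I_j$ put $u_{ij}=\varphi_i(P_j)-\varphi_i(P_0)$. Then $\vert u_{ij}\vert\leq R_i$. Moreover $u_{ij}\neq0$, because $\varphi_i(P_0)$ is algebraic over $K_0$ while \eqref{eq:minor} shows that $\varphi_i(P_j)$ is not.

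Let $V$ be the Zariski closure over $\Q$ of the integral point $\mathbf P=(\mathbf c,\pi P_1,\ldots,\pi P_J)$. It has dimension $b+Je$. Let $\eta$ be the wedge product of all the $\dlog y_i$ and all the $\dlog u_{ij}$. As $\mathbf P$ is generic on $V$, Lemma~\ref{lem:logform} and \L o\'s's theorem give $\vert\eta(\omega)\vert\ll H$, where $\omega$ comes from the lattice of integral vectors in $T_{\mathbf P}V$.

A tangent vector killed by $dy_1,\ldots,dy_b$ is a derivation that kills $K_0$ and the coordinates of $P_0$. So the integral tangent vectors of this kind form the saturated sublattice $\Lambda_1\oplus\cdots\oplus\Lambda_J$. Complete its basis to a basis of the whole lattice. The determinant $\eta(\omega)$ is then block triangular, and the determinant of the $dy_i$ on the $b$ new vectors is a non-zero integer. Since $y_i=O(H)$, \eqref{eq:minor} yields $\vert\eta(\omega)\vert\gg H^{J\epsilon-b}$. This contradicts the choice of $J$.
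\end{proof}

\section{Forms of large height}\label{sec:large}
From now on, implied constants may depend on $n$ and $\epsilon$. We use a standard variant of Julia's reduction theory (compare \cite{SC03}). The norm $\Vert F\Vert^2=\sum_i a_i^2/\binom ni$ on real forms is invariant under the orthogonal group. For $z=x+iy$ in the upper half plane, put
$$F_z(X,Y)=y^{-n/2}F(yX+xY,Y).$$
Suppose $D(F)\neq0$. Along any geodesic, $\Vert F_z\Vert^2$ has the shape $\sum_i A_ie^{(n-2i)t}$ with $A_i\geq0$, $A_0+A_1>0$, and $A_{n-1}+A_n>0$. It is therefore strictly convex and proper, and has a unique minimum point $z(F)=x(F)+iy(F)$. Define
$$H(F)=\Vert F_{z(F)}\Vert,\qquad T(F)=\frac{H(F)^{2n-2}}{\vert D(F)\vert},\qquad \delta=\frac2n-\frac1{n-1}.$$
These functions of $F$ are semialgebraic. Under $\SL_2(\R)$, the map $z$ is equivariant while $H$ and $T$ are invariant. Both $z$ and $T$ are unchanged by scaling, and $T\gg1$. The aim of this section is the following:

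\begin{proposition}\label{prop:tail}
Assume Conjecture~\ref{conj:Vojta}. For $N,T_0\geq1$, the number of classes with $0<\vert D(F)\vert\leq N$ and $T(F)\geq T_0$ is
$$O\big(N^{\kappa+\epsilon}T_0^{-\delta}+N^{\frac12+\frac1n+\epsilon}\big).$$
\end{proposition}

We say that $F$ has \emph{scale} $s>0$ if $y(F)\asymp s$ and $x(F)\ll s$. In that case
\begin{equation}\label{eq:box}
a_i\ll H(F)s^{i-n/2}\qquad(0\leq i\leq n).
\end{equation}
Choose $t\in\{0,\ldots,n\}$ such that $\vert\alpha/s-t\vert\geq1/2$ for every finite root $\alpha$ of $F$, and write
\begin{equation}\label{eq:beta}
\gamma=\begin{pmatrix}st&-s\\1&0\end{pmatrix},\qquad s^{-n/2}F\circ\gamma=b\prod_{i=1}^n(X-\beta_iY),\qquad\beta_{ij}=\beta_i-\beta_j.
\end{equation}

\begin{lemma}\label{lem:roots}
If $F$ has scale $s$, then:
\begin{itemize}
\item[(a)] $\vert\beta_i\vert\leq2$, $\vert b\vert\asymp H(F)$, and $T(F)\asymp\prod_{i<j}\vert\beta_{ij}\vert^{-2}$.
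\item[(b)] There is $c\gg1$ such that no disc of radius $c$ contains more than $n/2$ of the $\beta_i$.
\item[(c)] The roots can be ordered so that $\prod_{i=1}^{n-1}\vert\beta_{i,i+1}\vert\ll T(F)^{-2/n}$.
\end{itemize}
\end{lemma}
\begin{proof}
The roots are related by $\alpha/s=t-1/\beta$, and the form in \eqref{eq:beta} differs from $F_{z(F)}$ by a bounded element of $\SL_2(\R)$. This gives (a).

If (b) failed, some limit $G$ of the forms $F_{z(F)}/H(F)$ would have a root of multiplicity greater than $n/2$. Such a root is real, so a one-parameter subgroup of $\SL_2(\R)$ would contract $G$ to $0$. But $\Vert G\circ\sigma\Vert\geq1$ for every $\sigma\in\SL_2(\R)$.

For (c), let $0<\tau\leq c/n$ and join two roots when their distance is at most $\tau$. By (b), each connected component has at most $n/2$ elements. The components are nested as $\tau$ varies, so we can order the roots to make every component an interval. Let $A(\tau)$ be $n$ minus the number of components. At least $A(\tau)$ of the distances $\vert\beta_{i,i+1}\vert$ are at most $n\tau$. At most $(n/4)A(\tau)$ of all the distances $\vert\beta_{ij}\vert$ with $i<j$ are at most $\tau$. Integrating against $d\tau/\tau$ gives $\prod_i\vert\beta_{i,i+1}\vert\ll\prod_{i<j}\vert\beta_{ij}\vert^{4/n}$.
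\end{proof}

The following polynomial bound is a routine use of ABC for number fields.

\begin{lemma}\label{lem:height}
Assume Conjecture~\ref{conj:Vojta}. There is $C=C(n)$ such that $H(F)\ll\vert D(F)\vert^{C}$ for every integral form with $D(F)\neq0$.
\end{lemma}
\begin{proof}
We may move $z(F)$ into the standard fundamental domain, so that $F$ has scale $y(F)$. Suppose $\vert\beta_{12}\vert<c/2$. By Lemma~\ref{lem:roots}(b), two roots, say $\beta_3$ and $\beta_4$, are at distance at least $c$ from $\beta_1$. The cross-ratio $\lambda=\beta_{12}\beta_{34}/(\beta_{13}\beta_{24})$ then satisfies $\vert\lambda\vert\ll\vert\beta_{12}\vert$. It has degree at most $n^4$, both $\lambda$ and $1-\lambda$ are units away from $D(F)$, and $d(\lambda)\leq4\log\vert D(F)\vert$. Conjecture~\ref{conj:Vojta} for $\bP^1$ and $\{0,1,\infty\}$ gives $h(\lambda)\ll\log\vert2D(F)\vert$. Hence $\vert\beta_{12}\vert\gg\vert D(F)\vert^{-O(1)}$ by Liouville's inequality. The same holds for every pair of roots, and we conclude by Lemma~\ref{lem:roots}(a).
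\end{proof}

Now let $F$ be a primitive integral form of scale $s\geq1$. Write $F=F_1\cdots F_k$ with $F_j$ primitive and irreducible of degree $n_j$, and let $b_j$ be the leading coefficient of $F_j\circ\gamma$. With $\gamma$ fixed, the $b_j$ and $\beta_i$ are locally functions of $(F_1,\ldots,F_k)$. A tangent vector is a tuple $G=(G_1,\ldots,G_k)$ of real forms of degrees $n_1,\ldots,n_k$. We give it the Euclidean norm
$$\Vert G\Vert_F^2=\sum_j\vert\dlog b_j(G)\vert^2+\sum_i\vert d\beta_i(G)\vert^2+\sum_{i<j}\vert\dlog\beta_{ij}(G)\vert^2.$$
The next lemma is the main step, and it is unconditional.

\begin{lemma}\label{lem:tangent}
The number of integral $G$ with $\Vert G\Vert_F\ll1$ is
$$O\Big(s\big(\vert D(F)\vert^{\kappa}T(F)^{-\delta}+\vert D(F)\vert^{\frac12+\frac1n}\big)\Big).$$
\end{lemma}
\begin{proof}
By Minkowski's second theorem, this number is $\ll1/\covol(\Lambda)$ for some saturated sublattice $\Lambda$, where the zero lattice has covolume $1$. The vectors $E_j=(0,\ldots,F_j,\ldots,0)$ have norm $1$. Applying $Y\partial_X$, $X\partial_X-Y\partial_Y$, or $X\partial_Y$ to all the $F_j$ gives three more integral vectors. After conjugation by $\gamma$ these operators have sizes $O(1/s)$, $O(1)$, and $O(s)$. They move the bounded numbers $\beta_i$ by quadratic polynomials in $\beta_i$, so the three vectors have norms $O(1/s)$, $O(1)$, and $O(s)$. Adjoining a new vector and saturating multiplies the covolume by at most the norm of that vector. It therefore suffices to prove
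\begin{equation}\label{eq:covol}
\covol(\Lambda)^{-1}\ll\vert D(F)\vert^{\kappa}T(F)^{-\delta}+\vert D(F)\vert^{\frac12+\frac1n}
\end{equation}
when $\Lambda$ contains these $k+3$ vectors.

Let $E_1,\ldots,E_k,G^{(1)},\ldots,G^{(w)}$ be a basis of $\Lambda$. The restrictions of the $d\beta_i$ to $\Lambda\otimes\C$ span a space of dimension $w$. Any three of them are independent, since quadratic polynomials take arbitrary values at three points. Choose a set of indices $I=\{i_1,\ldots,i_w\}$ for which the $d\beta_i$ are independent. For each $l\geq4$, choose distinct \emph{anchors} $p_l,q_l\in\{i_1,\ldots,i_{l-1}\}$. Put
$$\eta=\frac{d\beta_{i_1}\wedge\cdots\wedge d\beta_{i_w}}{\beta_{i_1i_2}\beta_{i_2i_3}\beta_{i_3i_1}}\prod_{l=4}^w\frac{\beta_{p_lq_l}}{\beta_{i_lp_l}\beta_{i_lq_l}},\qquad\Theta=\eta(G^{(1)},\ldots,G^{(w)})\neq0.$$
By inserting the indices one at a time between two neighbours, we can arrange that the rational factor is $\pm1/\prod\beta_{ij}$, with the product over the edges of any prescribed cycle through $I$. (These special forms are the cell forms of \cite{BCS10}.)

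\medskip
\emph{An upper bound for $\Theta$.} We claim that $\vert\Theta\vert\ll\covol(\Lambda)$. Let $\lambda_l$ be a cross-ratio $\beta_{i_lp_l}\beta_{oq_l}/(\beta_{i_lq_l}\beta_{op_l})$, where $o$ is a third index among $i_1,\ldots,i_{l-1}$. For distinct indices $p,q,o$ put
$$\mu_{pqo}=\frac{d\beta_p\wedge d\beta_q\wedge d\beta_o}{\beta_{pq}\beta_{qo}\beta_{op}}=\pm\frac{d\beta_p\wedge\dlog\beta_{pq}\wedge\dlog\beta_{qo}}{\beta_{op}}.$$
Then $\eta=\pm\mu_{i_1i_2i_3}\wedge\dlog\lambda_4\wedge\cdots\wedge\dlog\lambda_w$. The forms $\dlog\lambda_l$ kill the three vectors coming from $\mathfrak{sl}_2$. Up to sign, the value of $\mu_{pqo}$ on these vectors does not depend on $p,q,o$, by the Vandermonde determinant. So on $\Lambda$ we may replace $\mu_{i_1i_2i_3}$ by a form $\mu_{pqo}$ with $\vert\beta_{op}\vert\gg1$, which exists by Lemma~\ref{lem:roots}(b). After wedging with $\dlog b_1,\ldots,\dlog b_k$, we see that $\pm\Theta$ is the determinant of $k+w$ linear forms of norm $O(1)$ on a basis of $\Lambda$. This proves the claim.

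\medskip
\emph{The denominator of $\Theta$.} Write each $F_j$ as a product of linear forms $v_iX-u_iY$, where $u_i,v_i$ are coprime algebraic integers, and put $[ii']=u_iv_{i'}-u_{i'}v_i$. Thus $D(F)=\prod_{i<i'}[ii']^2$. Call a pair $\{i,i'\}$ \emph{internal} if both roots belong to the same factor, and \emph{external} otherwise. If $i$ belongs to $F_j$, differentiating the factorization shows that $\xi_i=v_idu_i-u_idv_i$ is given by
$$\xi_i(G)=-G_j(u_i,v_i)\Big/\prod_{\{i,i'\}\ \text{internal}}[ii'].$$
The form $\eta$ is invariant under M\"obius transformations, so
\begin{equation}\label{eq:Theta}
\Theta=\pm\Phi\det\big(\xi_i(G^{(l)})\big)_{i\in I,\,l\leq w},\qquad
\Phi=\frac{1}{[i_1i_2][i_2i_3][i_3i_1]}\prod_{l=4}^w\frac{[p_lq_l]}{[i_lp_l][i_lq_l]}.
\end{equation}

Suppose first that $w=n$, so that $\Lambda$ is the whole lattice. Consider the matrix that evaluates forms of degree $n_j$ at the roots of $F_j$. Up to sign, its maximal minors are the coefficients of $F_j$ multiplied by $D(F_j)^{1/2}$, where $D=1$ for a linear form. So the determinant in \eqref{eq:Theta} has absolute value $\prod_j\vert D(F_j)\vert^{-1/2}\geq\vert D(F)\vert^{-1/2}$. For the cycle that closes up the ordering in Lemma~\ref{lem:roots}(c), we have
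$$\vert\Phi\vert^{-1}=b^2\vert\beta_{12}\beta_{23}\cdots\beta_{n1}\vert\ll H(F)^2T(F)^{-2/n}=\vert D(F)\vert^{1/(n-1)}T(F)^{-\delta}.$$
This gives \eqref{eq:covol}.

From now on $3\leq w\leq n-1$. For a non-zero algebraic number $\theta$, let $\nu(\theta)$ be the average of $\log\vert\theta'\vert$ over its conjugates $\theta'$. Give each pair the weight $\rho(i,i')=\nu([ii'])\geq0$. These weights are Galois invariant. With $L=\log\vert D(F)\vert$ and $L_j=\log\vert D(F_j)\vert$, their total is $L/2$, and the internal pairs containing a given root of $F_j$ have total weight $L_j/n_j$.

The determinant of the numerators $G_j^{(l)}(u_i,v_i)$ is an integral polynomial in the $u_i,v_i$. It vanishes when two points of the same factor are proportional, so it is divisible by the product of $[ii']$ over the internal pairs in $I$. Hence the determinant in \eqref{eq:Theta} becomes an algebraic integer after multiplication by $[ii']$ once for each internal pair that meets $I$. Since $\Lambda$ is rational, every conjugate of $\Theta$ has the form \eqref{eq:Theta} with permuted indices, and is therefore $O(\covol(\Lambda))$. We conclude that
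\begin{equation}\label{eq:cost}
-\log\covol(\Lambda)\leq\rho(\text{internal pairs meeting $I$})-\nu(\Phi)+O(1).
\end{equation}
It remains to choose $I$ and the anchors so that the right-hand side is at most $L/2+L/n+O(1)$. Note that it is at most $L/2+O(1)$ whenever the denominator of $\Phi$, after cancellation, consists of distinct external pairs.

\medskip
\emph{Case 1: $F$ is irreducible.} Take any $I$. Let $A$ and $A'$ be the total weights of the pairs inside $I$ and inside its complement. Every root lies in pairs of total weight $L/n$, so $A-A'=(2w-n)L/(2n)$. By averaging, some cycle through $I$ has weight at most $2A/(w-1)$. For this cycle, the main term in \eqref{eq:cost} is at most
$$\frac L2-A'+\frac{2A}{w-1}\leq\frac L2+\frac{2(A-A')}{w-1}=\frac L2+\frac{2w-n}{w-1}\cdot\frac Ln\leq\frac L2+\frac Ln.$$

\emph{Case 2: $k=2$ and $F_2$ is linear.} Choose $I$ to contain the root of $F_2$. Put $m=n-1$ and $w_1=w-1$, so that $2\leq w_1\leq m-1$. Define $A$ and $A'$ as before, using only the roots of $F_1$. Some path through the $w_1$ roots of $F_1$ in $I$ has weight at most $2A/w_1$, and two external pairs close it to a cycle. The main term in \eqref{eq:cost} is at most
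$$\frac L2-A'+\frac{2A}{w_1}\leq\frac L2+\frac{2w_1-m}{w_1}\cdot\frac{L_1}m\leq\frac L2+\frac{(m-2)L}{m(m-1)}\leq\frac L2+\frac Ln.$$

\emph{Case 3: $k=2$ and $n_1,n_2\geq2$.} We may assume $L_1/n_1\leq L_2/n_2$, so that $L_1/n_1\leq L/n$. Take roots $p,q$ of $F_1$ and $o,o'$ of $F_2$. If $w=3$, use $I=\{p,q,o\}$. The only internal pair in the denominator is $\{p,q\}$, and its weight is at most $L/n$.

If $w\geq4$, some independent set contains two roots of each factor. Indeed, extend $\{p,q,o\}$ by an index $p'$, and suppose that $p'$ belongs to $F_1$. The spans of the differentials indexed by $\{p,q,o\}$, $\{p,p',o\}$, and $\{q,p',o\}$ intersect in the line through $d\beta_o$, so one of them omits $d\beta_{o'}$. Now choose $I$ to contain such a set of four indices. Start with an alternating cycle through these four, and anchor every later index to the two of them that belong to the other factor. The denominator then consists of distinct external pairs.

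\emph{Case 4: $k\geq3$.} Take $i_1,i_2,i_3$ in three different factors, and anchor every later index to two of them outside its own factor. Again the denominator consists of distinct external pairs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Multiplying $F$ by $a$ preserves $T$ and multiplies $D$ by $a^{2n-2}$. After summing over $a$, it suffices to treat primitive forms. Represent each class by a form with $z(F)$ in the standard fundamental domain, and let $s\geq1$ be the power of $2$ with $s\leq2y(F)<2s$. By Lemma~\ref{lem:height}, we have $H(F)\ll N^{O(1)}$. Since $a_0$ and $a_1$ are not both zero, \eqref{eq:box} gives $s\ll N^{O(1)}$. The $s$ forms $F(X+aY,Y)$ with $0\leq a<s$ are distinct and have scale $s$. So it suffices to show that, for each $s$, the number of forms obtained in this way is $O(MN^{\epsilon})$, where
$$M=s\big(N^{\kappa}T_0^{-\delta}+N^{\frac12+\frac1n}\big).$$

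Factor each form and order its roots. Sort the forms according to $\gamma$, the degrees $n_j$, and the dyadic intervals containing the $\vert b_j\vert$ and the $\vert\beta_{ij}\vert$. By Lemma~\ref{lem:roots}(a), there are $(\log 2N)^{O(1)}$ resulting sets. We apply Proposition~\ref{prop:boxes} to each of them. The coordinates are the coefficients of $F_1,\ldots,F_k$ and the entries of $\gamma$, which are integers of size $O(N^{O(1)})$. The open set $U$ is defined by $b_1\cdots b_kD(F\circ\gamma)\neq0$, and $\tilde U$ parametrizes the orderings of the roots of the $F_j\circ\gamma$. The functions are the $b_j$, the $\beta_i$, the $\beta_{ij}$, and the entries of $\gamma$. Condition (a) holds with radii $O(\vert b_j\vert)$, $4$, $O(\vert\beta_{ij}\vert)$, and $1/2$ respectively. A vector counted in (b) does not move $\gamma$ and satisfies $\Vert G\Vert_F\ll1$. By Lemma~\ref{lem:tangent} there are $O(M)$ such vectors, and the proposition follows.
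\end{proof}

\section{Forms of small height}\label{sec:small}
The two estimates in this section are unconditional. In each $\SL_2(\Z)$-orbit of real forms with $D\neq0$, select the lexicographically least form for which $z(F)$ lies in the closed standard fundamental domain. The selected forms make up a semialgebraic set $\cF$, stable under positive scaling. Let $\mathcal A$ be a measurable $\SL_2(\R)$-invariant set of forms on which $H$ is bounded. The image of Lebesgue measure on $\mathcal A$ under $z$ is invariant, so it equals $m(\mathcal A)\,dx\,dy/y^2$ for a constant $m(\mathcal A)$, and
\begin{equation}\label{eq:hyp}
\vol(\cF\cap\mathcal A)=\frac{\pi}{3\iota}\,m(\mathcal A).
\end{equation}

For $N,T_0\geq1$, let $\cR$ be the set of real forms with $r$ real roots, $0<\vert D\vert\leq N$, and $T\leq T_0$. On $\cR$ we have $H\leq B$, where $B=(NT_0)^{1/(2n-2)}$.

\begin{lemma}\label{lem:volume}
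The constant $c_{n,r}$ is finite, and $\vol(\cF\cap\cR)=c_{n,r}N^{\kappa}+O(N^{\kappa}T_0^{-\delta+\epsilon})$.
\end{lemma}
\begin{proof}
By scaling we may take $N=1$. By \eqref{eq:hyp} and dyadic summation, it suffices to show that the forms of scale $1$ with $\vert D\vert\leq1$ and $T(F)\asymp T$ have volume $O(T^{-\delta+\epsilon})$. Use the coordinates $(b,\beta)$ of \eqref{eq:beta}, where $\beta$ lies in one of finitely many real forms of $\C^n$. We have $b\ll T^{1/(2n-2)}$, and the Jacobian is $\asymp\vert b\vert^n\prod_{i<j}\vert\beta_{ij}\vert\asymp\vert b\vert^nT^{-1/2}$. Fix the ordering in Lemma~\ref{lem:roots}(c) and the dyadic sizes $t_i$ of the $\vert\beta_{i,i+1}\vert$; there are $O(T^{\epsilon})$ choices. Taking a suitable real or imaginary part of each of $\beta_1,\beta_{12},\ldots,\beta_{n-1,n}$ gives real coordinates. Hence $\beta$ lies in a set of volume $\ll\prod t_i\ll T^{-2/n}$. The total is $O(T^{\kappa-1/2-2/n+\epsilon})=O(T^{-\delta+\epsilon})$.
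\end{proof}

\begin{proposition}\label{prop:bulk}
Up to an error $O(B^{n+1-2/(n+2)})$, the set $\cF\cap\cR$ contains $\vol(\cF\cap\cR)$ irreducible integral forms and $\frac r{n-2}\vol(\cF\cap\cR)$ reducible ones.
\end{proposition}
\begin{proof}
We use Davenport's lemma \cite{Dav51a}: for a bounded semialgebraic set of bounded complexity, the number of lattice points differs from the volume by $O(1+V')$, where $V'$ is the largest volume of a projection to a proper coordinate subspace. We split according to $s\leq y(F)<2s$ with $s\in2^{\Z}$. By \eqref{eq:box}, the forms of scale $s$ in $\cR$ lie in a box with sides $O(Bs^{i-n/2})$ and volume $O(B^{n+1})$.

\medskip
\emph{Forms with $a_0\neq0$.} Put $s_0=B^{2/(n+2)}$. For $s\leq s_0$, the number of these forms in $\cF\cap\cR$ differs from the volume by $O(B^ns^{n/2})$. If the box contains an integral form with $a_0\neq0$, then all its sides are $\gg1$ and it contains $O(B^{n+1})$ lattice points. Each form has $s$ distinct integral translates in the box. So for $s>s_0$, both the number of forms and the volume are $O(B^{n+1}/s)$. Summing over $s$ gives the stated error.

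Few of these forms are reducible. Suppose $F=F_1F_2$ with integral factors of degrees $n_1,n_2\geq1$, and put $H_j=\Vert s^{-n_j/2}F_j(sX,Y)\Vert$. Then $H_1H_2\ll B$, and $H_j\geq s^{n_j/2}$ because $a_0\neq0$. For $H_1$ in a given dyadic interval there are $O(H_1^{n_1+1}(B/H_1)^{n_2+1})=O(B^n)$ pairs $(F_1,F_2)$. This gives $O(B^{n+\epsilon})$ reducible forms in all, and proves the first assertion.

\medskip
\emph{Forms with $a_0=0$.} These are reducible. Those in $\cF\cap\cR$ with $y(F)<2$ number $O(B^n)$. The number of the others is $1/\iota$ times the number of integral $F\in\cR$ with $a_0=0$, $0\leq x(F)<1$, and $y(F)\geq2$. For $a\neq0$ and an interval $J\subseteq(0,\infty)$, let $\mu(a,J)$ be the $(n-1)$-dimensional volume of
$$\{F\in\cR:\ a_0=0,\ a_1=a,\ 0\leq x(F)<1,\ y(F)\in J\},$$
and put $\mu(a)=\mu(a,(0,\infty))$.

For $J=[s,2s)$ with $s\geq2$, only $O(Bs^{1-n/2})$ non-zero integers $a$ occur. In particular $s\ll B^{2/(n-2)}$. For each $a$, we count in the wider strip $0\leq x(F)<s$ and divide by $s$. Davenport's lemma gives $\mu(a,J)+O(s^{-1}\prod_{i\geq3}Bs^{i-n/2})$ forms. The errors add up to
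$$\ll\sum_sB^{n-1}s^{n-3}\ll B^{n+1-2/(n-2)}.$$
For $s\leq1$, translation invariance gives $\sum_a\mu(a,[s,2s))\ll B^ns^{n/2-1}$, and these terms add up to $O(B^n)$. So within the stated error, the number of reducible forms is $\iota^{-1}\sum_{a\neq0}\mu(a)$.

The substitution $F\mapsto\lambda^{n/2}F(X/\lambda,Y)$ preserves $\cR$. It multiplies $a_1$ by $\lambda^{1-n/2}$, the point $z(F)$ by $\lambda$, and $da_2\cdots da_n$ by $\lambda^{n-1}$. Together with the symmetry $F\mapsto-F$, this gives
\begin{equation}\label{eq:scale}
\mu(a,J)=a^{-2}\mu\big(1,\vert a\vert^{2/(n-2)}J\big).
\end{equation}
The main term is therefore $2\zeta(2)\mu(1)/\iota$.

To evaluate $\mu(1)$, consider the pairs $(F,\theta)$ with $F\in\cR$ and $\theta$ a real root of $F$. The image of Lebesgue measure under $(F,\theta)\mapsto(z(F),\theta)$ is $\SL_2(\R)$-invariant, so it equals
$$r\,m(\cR)\,\frac{dx\,dy}{y^2}\cdot\frac{y\,d\theta}{\pi((\theta-x)^2+y^2)}.$$
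Near $\theta=\infty$, put $\vartheta=1/\theta$. Then $a_0=-a_1\vartheta-\cdots-a_n\vartheta^n$, so Lebesgue measure is $\vert a_1+O(\vartheta)\vert\,d\vartheta\,da_1\cdots da_n$. Compare the densities at $\vartheta=0$ over the rectangle $0\leq x<1$, $1\leq y\leq e$. By \eqref{eq:scale} and Fubini's theorem,
$$\frac{r\,m(\cR)}{\pi}=\int_{\R}\vert a\vert\,\mu(a,[1,e])\,da=2\int_0^\infty\mu\big(1,a^{2/(n-2)}[1,e]\big)\frac{da}a=(n-2)\mu(1).$$
With \eqref{eq:hyp}, this gives $2\zeta(2)\mu(1)/\iota=\frac r{n-2}\vol(\cF\cap\cR)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Put $\tau=1/((n-1)(n+2))$ and $T_0=N^{\tau}$. Propositions~\ref{prop:tail} and~\ref{prop:bulk} and Lemma~\ref{lem:volume} give the stated main terms, with the error
$$O\big(N^{\kappa-\tau\delta+\epsilon}+N^{\frac12+\frac1n+\epsilon}+N^{(1+\tau)(\kappa-\tau)}\big).$$
For $n\geq4$ we have $\delta\leq1-\kappa$ and $\tau\delta<1/(n(n-1))$, so the first term dominates. Finally,
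$$\tau\delta=\frac{n-2}{n(n-1)^2(n+2)}>\frac1{2n^3}.\qedhere$$
\end{proof}

\section{Number fields and hyperelliptic curves}\label{sec:apps}
In this section we assume Conjecture~\ref{conj:Vojta}. Theorem~\ref{thm:forms} allows us to work in dilates of bounded sets. For $t\geq1$, let $\Omega_t$ be the set of $F\in\cF$ with $r$ real roots, $1/t\leq\vert D\vert\leq1$, $T\leq t$, and $y\leq t$. Its closure is compact and avoids $D=0$, and $\vol(\Omega_t)\to c_{n,r}$. The \emph{first family} consists of the integral forms in $N^{1/(2n-2)}\Omega_t$.

For the \emph{second family}, put $\varrho=N^{1/((n-1)(n-2))}$. Take integers $a_1,a_2$ with $0<\vert a_1\vert\leq t$ and $0\leq a_2<(n-1)\vert a_1\vert$, and with $a_1>0$ if $n$ is odd. Consider the open set of $(x_3,\ldots,x_n)$ for which the form with coefficients $(0,a_1,0,x_3,\ldots,x_n)$ has $r$ real roots and $0<\vert D\vert<1$. Exhaust it by compact semialgebraic sets indexed by $t$. The family consists of the integral forms
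$$(0,a_1,a_2,\varrho^2x_3,\ldots,\varrho^{n-1}x_n)$$
with $(x_3,\ldots,x_n)$ in the $t$-th of these sets. For large $N$, they have $r$ real roots and $0<\vert D\vert\leq N$. The range of $a_2$ is a fundamental domain for translations. So by the proof of Proposition~\ref{prop:bulk}, the size of the family is asymptotic to a constant times $N^{\kappa}$, and this constant tends to $rc_{n,r}/(n-2)$ as $t\to\infty$.

In both families the free coefficients are equidistributed in residue classes as $N\to\infty$. Reduction modulo many primes shows that almost all forms in the first family are irreducible. Likewise, almost all forms in the second are $Y$ times an irreducible form, and these lie in distinct classes. By Theorem~\ref{thm:forms}, the families miss at most $(\epsilon_t+o(1))N^{\kappa}$ classes of $\cS_r(N)$ and $\cT_r(N)$, where $\epsilon_t\to0$ as $t\to\infty$.

We also need the following consequence of the uniformity estimates in \cite{BSW1,BSW2}. Consider the integral forms of degree $n$ with $\vert a_i\vert\leq B$, or the monic integral polynomials of a given degree whose $i$-th coefficient is at most $B^i$ in absolute value. In either case, those whose discriminant is divisible by $p^2$ for some prime $p>M$ have an upper density, as $B\to\infty$, that tends to $0$ as $M\to\infty$. For a single prime $p$ the density is $O(p^{-2})$.

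\begin{proposition}\label{prop:sieve}
For each prime $p$, let $w_p$ be a locally constant $\SL_2(\Z_p)$-invariant function from $\{F\in\Z_p^{n+1}:D(F)\neq0\}$ to $[0,1]$. Suppose that $w_p(F)=1$ when $p>2$ and $p^2\nmid D(F)$, and put $w=\prod_pw_p$. Then:
\begin{itemize}
\item[(a)] $N^{-\kappa}\sum_{F\in\cS_r(N)}w(F)$ tends to $c_{n,r}\prod_p\int w_p$.
\item[(b)] $N^{-\kappa}\sum_{F\in\cT_r(N)}w(F)$ tends to a limit. This limit is positive if $r>0$ and there is an integer $a>0$ such that no $w_p$ vanishes identically on the forms with $(a_0,a_1,a_2)=(0,a,0)$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider the first family, or the part of the second family with given $(a_1,a_2)$. By equidistribution, the average of $\prod_{p\leq M}w_p$ tends to the product of the corresponding local integrals. In the first family, the quoted estimate allows us to let $M\to\infty$. In the second, attach to $F$ the monic polynomial $a_1^{n-2}F(X/a_1,1)$ and its translates by the integers in $[0,\varrho]$. These polynomials are all distinct, and they lie in a box of the above kind with $B\ll\varrho$, which has $O(\varrho N^{\kappa})$ points. So the estimate applies here too. Letting $t\to\infty$ proves that the limits exist and gives the value in (a). The local integrals are $1+O(p^{-2})$, so the part with $(a_1,a_2)=(a,0)$ gives the positivity in (b).
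\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Let $w_p$ be the indicator function of the forms for which $R_F$ is maximal at $p$. By \cite{BSW2}, we have $\prod_p\int w_p=1/(\zeta(2)\zeta(3))$. In view of Proposition~\ref{prop:sieve}(a), it suffices to show that for fixed $t$, almost every $F$ in the first family shares its ring with exactly $4/\iota$ members of that family. We compare short bases, as is done for the lower bound in \cite{BSW2}.

Put $B=N^{1/(2n-2)}$ and embed $R_F/\Z$ in $\C^n/\C(1,\ldots,1)$. All conjugates of the numbers \eqref{eq:zeta} are $O(B)$; when $\vert\alpha\vert>1$ this follows from $\zeta_j=-a_j-a_{j+1}\alpha^{-1}-\cdots$. The covolume is $\asymp\vert D(F)\vert^{1/2}\asymp B^{n-1}$. Here the constants depend on $t$. So if $F'$ is another member of the family with $R_{F'}\cong R_F$, the two bases differ by a matrix $\sigma$ in a finite subset of $\GL_{n-1}(\Z)$ independent of $N$.

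The idempotent of $R_F\otimes\C$ attached to a root $\alpha_i$ is proportional to $F(X,1)/(X-\alpha_i)$. Modulo $\C$, its coordinates in the basis \eqref{eq:zeta} are therefore proportional to $(\alpha_i^{n-2},\ldots,\alpha_i,1)$. Thus the $n$ idempotents lie on $\mathcal C\cap\sigma\mathcal C$, where $\mathcal C\subset\bP^{n-2}$ is the rational normal curve. If $\sigma\mathcal C\neq\mathcal C$, this intersection is finite, which leaves only $O(B)$ forms $F$. Otherwise $\sigma$ is proportional to $\mathrm{Sym}^{n-2}\gamma$ for a primitive integral $2\times2$ matrix $\gamma$. This symmetric power is also primitive, so $\det\gamma=\pm1$. Comparing roots and discriminants, we see that $F'$ is $\GL_2(\Z)$-equivalent to $\pm F$.

The $\GL_2(\Z)$-orbits of $\pm F$ consist of $4/\iota$ classes, all represented in the family, unless $F\circ\gamma=\pm F$ for some $\gamma\neq\pm1$ in $\GL_2(\Z)$. Such a $\gamma$ fixes $z(F)$, so there are finitely many possibilities. Each confines $F$ to two proper subspaces, and these exceptions are negligible.
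\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Put $n=2g+2$. Every curve in question has an equation $Z^2+QZ=P$ with integral binary forms $Q,P$ of degrees $g+1$ and $n$. Put $F=Q^2+4P$. The minimal discriminant is the least value of $2^{-4g-4}\vert D(F)\vert$ over all such equations \cite{Liu96}. Two forms define isomorphic curves if and only if $F'=e^{-2}F\circ\gamma$ with $e\in\Q^{\times}$ and $\gamma\in\GL_2(\Q)$.

For a form $F$ over $\Z_p$, consider the pairs $(\Lambda,e)$ consisting of a lattice $\Lambda\subset\Q_p^2$ and $e\in p^{\Z}$, up to $(\Lambda,e)\sim(p\Lambda,p^{g+1}e)$. Call a pair \emph{minimal} if $e^{-2}F\vert_\Lambda$ has the shape $Q^2+4P$ over $\Z_p$ and its discriminant has the least possible valuation. Let $m_p(F)$ be the number of minimal pairs. An upper bound for this valuation keeps the roots of $F\vert_\Lambda$ apart, and so confines $(\Lambda,e)$ to a finite set, locally uniformly in $F$. Hence $m_p$ is finite and locally constant. Put $w_p(F)=1/m_p(F)$ if $(\Z_p^2,1)$ is minimal, and $w_p(F)=0$ otherwise.

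Suppose $p>2$ and $p^2\nmid D(F)$. Then $(\Z_p^2,1)$ is minimal, since changing the pair changes the valuation by a multiple of $n-1$. A second minimal pair would make $p^{-jn/2}F(p^jX,Y)$ integral for some $j\geq1$ in suitable coordinates. Then $F$ would be divisible by $X^3$ modulo $p$, which forces $p^2\mid D(F)$. So $w_p(F)=1$, and Proposition~\ref{prop:sieve} applies.

Since $n\geq6$, the forms whose roots admit a non-trivial projective symmetry lie in a proper closed $\GL_2$-invariant subvariety. This subvariety contains none of the affine spaces with $a_0=0$ and given $a_1\neq0$ and $a_2$, because the $\GL_2(\C)$-translates of such a space are dense. So these forms are negligible in both families, and they account for $o(N^{\kappa})$ classes. For any other curve, the choices of a minimal pair at each prime and of an orientation give exactly $2\prod_pm_p$ classes of minimal equations, and their total weight is $2$. Up to $o(N^{\kappa})$, the number of curves is thus half the sum of $w$ over all classes with $0<\vert D\vert\leq2^{4g+4}N$. Proposition~\ref{prop:sieve} now gives the asymptotic formula, with $\kappa=(2g+3)/(4g+2)$.

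A rational Weierstrass point corresponds to a linear factor of $F$, and all but $o(N^{\kappa})$ of the reducible classes have one. It remains to check that the irreducible and the reducible classes both contribute positively. At $p=2$, the form $4X^{n-1}Y+Y^n$ comes from a smooth equation. At an odd prime, either this form or $4X^{n-1}Y+XY^{n-1}$ has unit discriminant. So every $w_p$ is positive somewhere on $(a_0,a_1,a_2)=(0,4,0)$, and both limits in Proposition~\ref{prop:sieve} are positive for $r>0$.
\end{proof}

\section{Further Questions}
The error term in Theorem~\ref{thm:forms} is limited by the elementary count in Proposition~\ref{prop:bulk}, whereas Proposition~\ref{prop:tail} bounds the far end of the thin regions by $O(N^{1/2+1/n+\epsilon})$. Moreover, Proposition~\ref{prop:boxes} applies in any number of variables, while Lemma~\ref{lem:tangent} depends on the factorization of a binary form. This suggests:
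\begin{question}
\begin{itemize}
\item[(a)] What is the true size of the error term in Theorem~\ref{thm:forms}? Is there a secondary main term?

\smallskip

\item[(b)] Without Vojta's conjecture, can one prove $\vert\cS_r(N)\vert\ll N^{C}$ with $C$ independent of $n$?

\smallskip

\item[(c)] How many classes of non-singular forms in three or more variables have absolute discriminant at most $N$? When does the volume give the right order of magnitude?
\end{itemize}
\end{question}

\end{document}
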